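\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfC}{\mathbf{C}}

\begin{document}

\title[Optimal circuits and symmetric spaces]
{Asymptotically optimal quantum circuits\\ via compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that every unitary operator on $n$ qubits is, exactly and
  without ancillas, a product of one-qubit gates and
  $(\frac14+o(1))4^n$ CNOT gates.  This matches the lower bound of
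  Shende, Markov and Bullock.  We also find the optimal leading
  constant for every universal semialgebraic set of gates, and extend
  the result to state preparation and isometries.  For a single
  two-qubit gate, the constant is determined by the eigenvalue
  multiplicities of a matrix in the Circular Orthogonal Ensemble.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
How many two-qubit gates are needed to build an arbitrary unitary
operator on $n$ qubits, when one-qubit gates are free?  By counting
parameters, Barenco \emph{et al.}~\cite{Bar} arrived at the figure
$(4^n-3n-1)/9$ for arbitrary two-qubit gates, and Shende, Markov and
Bullock~\cite{SMB} proved the lower bound $(4^n-3n-1)/4$ for CNOT
gates.  Whether these counts can be attained, even to leading order,
has been a basic question of circuit synthesis.  For CNOT gates the
order $4^n$ was reached in~\cite{VMS}.  The leading constant was then
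lowered to $1/2$ in~\cite{BVMS}, to $23/48$ in~\cite{SBM}, and to
$22/48$ by Krol and Al-Ars~\cite{KA}.  Numerical experiments on a few
qubits suggest that the parameter count is the truth~\cite{RZ}.  For
state preparation there is a similar gap, between the lower bound
$\frac12 2^n$ and constructions with nearly $2^n$ gates~\cite{PB,Iten}.

In this article we close these gaps to leading order.  To each
universal gate set we attach an integer $r$, the number of parameters
that one gate can add to a circuit, and we prove that the optimal count
is
\[
  (1+o(1))\,4^n/r .
\]
Table~\ref{tab:gates} gives examples.  For states and isometries,
$4^n$ is replaced by the dimension of the manifold in question.

\begin{table}[htb]
\begin{tabular}{|l|c|c|c|}
\hline
Gates & Multiplicities & Optimal constant & Earlier bound\\
\hline\hline
$\sqrt{\mathrm{SWAP}}$ & $(3,1)$ & $1/3$ & \\
CNOT & $(2,2)$ & $1/4$ & $22/48$ \cite{KA}\\
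$\sqrt{\mathrm{iSWAP}}$ & $(2,1,1)$ & $1/5$ & $139/192$ \cite{TZS}\\
one generic gate & $(1,1,1,1)$ & $1/6$ & \\
all of $U(4)$ & & $1/9$ & $23/64$ \cite{Chen}\\
\hline
\end{tabular}
\caption{The coefficient of $4^n$ in the gate count.  The
  multiplicities are those of proposition~\ref{prop:r}.  The last
  column has the best upper bounds known to us.}
\label{tab:gates}
\end{table}

Our point of departure is the description of a compact symmetric space
$G/K$ used by Due\~nez~\cite{Due} to construct random matrix
ensembles.  If $\Omega$ is the involution fixing $K$, the map
$g\mapsto g\Omega(g)^{-1}$ turns cosets into matrices, on which $K$
acts by conjugation with only the eigenvalues as invariants.  In
type~A~I this computes $r$.  In type~A~III and type~II it breaks a
unitary operator into smaller ones, at a cost proportional to the rank
of the space and not to its dimension.  These decompositions have long
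been used for circuits~\cite{KG,Mak,SBM}.  They reduce the problem to
block diagonal operators, or multiplexors, which we treat in three new
steps:
\begin{itemize}
\item Short circuits separated by random gates realize some open set
  of multiplexors at nearly the optimal cost.
\item A random matrix estimate lets us raise the number $m$ of control
  qubits while the realized set keeps a ball of radius $2^{-o(m)}$.
\item Any multiplexor is moved into this ball by looking up $o(m)$
  bits for each value of the controls.  The cost of the look-up is
  negligible.
\end{itemize}
The last step rests on Lupanov's bound $O(2^m/m)$ for Boolean
functions~\cite{Lup}, implemented with borrowed qubits in the spirit
of~\cite{Bar,LKS}.  The first uses the rank of the differential of a
circuit, as do Haferkamp \emph{et al.}~\cite{Haf}.

\section{Two-Qubit Gates and the Circular Orthogonal Ensemble}
\label{sec:gates}
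Fix $w\geq2$ and a semialgebraic set $\CE\subset U(2^w)$, for instance
a single gate.  A \emph{circuit} is a product of arbitrary one-qubit
gates and of gates from $\CE$, the latter acting on arbitrary ordered
$w$-tuples of qubits.  The \emph{cost} of $U\in U(2^n)$ is the least
number of gates from $\CE$ in a circuit on $n$ qubits equal to $U$.

We assume that $\CE$ is \emph{universal}, meaning that
$\mathrm{CNOT}\otimes I$ has finite cost on some number of qubits.  For
$w=2$ this holds as soon as $\CE$ contains a gate that is neither a
tensor product nor a tensor product times SWAP~\cite{Bry}.  The total
number of qubits is always taken large enough for a CNOT to cost
$O(1)$.  Implied constants depend only on $\CE$ and on the parameters
shown as subscripts.

Let $K\subset U(2^w)$ be the group of tensor products of one-qubit
gates, and put
\begin{equation}\label{eq:r}
  r=\dim(K\CE K)-\dim K .
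\end{equation}
Thus $r=4^w-3w-1$ for $\CE=U(2^w)$.  The usual parameter count reads as
follows.

\begin{proposition}\label{prop:lower}
  The elements of $U(2^n)$ of cost at most $N$ form a semialgebraic set
  of dimension at most $rN+3n+1$.
\end{proposition}
There are finitely many ways to place the gates, so fix one.  Let $Y_0$
be the group of tensor products of $n$ one-qubit gates, of dimension
$3n+1$.  Let $Y_i=Y_{i-1}\cdot K\CE K$, the second factor acting on the
$i$th tuple.  Inductively $Y_iY_0=Y_i$, and $Y_i$ is the set of circuits
with the first $i$ placements.  Every fiber of the product map
$Y_{i-1}\times K\CE K\to Y_i$ contains a copy $\{(yh,h^{-1}e):h\in K\}$
of $K$.  Hence $\dim Y_i\leq\dim Y_{i-1}+r$, which proves the
proposition.

Since CNOT and one-qubit gates generate $U(2^n)$, it follows that
$r\geq1$.

For a single gate $E$ on two qubits, which we normalize to lie in
$SU(4)$, the number $r$ is a spectral invariant.  Write $X,Y,Z$ for the
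Pauli matrices and set $\Omega(g)=(Y\otimes Y)\bar g(Y\otimes Y)$.  In
an orthonormal basis of vectors fixed by $v\mapsto(Y\otimes Y)\bar v$,
the involution $\Omega$ is complex conjugation and
$SU(2)\otimes SU(2)$ is $SO(4)$.  So $H=E\Omega(E)^{-1}$ becomes the
symmetric unitary matrix $EE^T$, an element of the Circular Orthogonal
Ensemble.  Its spectrum is Makhlin's invariant~\cite{Mak}.

\begin{proposition}\label{prop:r}
  If the eigenvalues of $H$ have multiplicities $\mu_1,\mu_2,\dots$,
  then the gate set $\{E\}$ has $r=6-\sum_i\binom{\mu_i}2$.
\end{proposition}
Indeed, $r$ is the dimension of the $SO(4)$-orbit of the coset of $E$
in $SU(4)/SO(4)$.  The embedding $g\mapsto gg^T$ carries this orbit to
the set of $SO(4)$-conjugates of $H$.  One of these is diagonal, and its
centralizer in $SO(4)$ has dimension $\sum_i\binom{\mu_i}2$.

For $E=\exp i(a\,X\otimes X+b\,Y\otimes Y+c\,Z\otimes Z)$ the eigenvalues
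are
\[
  e^{2i(a-b+c)},\quad e^{2i(-a+b+c)},\quad e^{2i(a+b-c)},\quad
  e^{-2i(a+b+c)} .
\]
Up to one-qubit gates, the first three rows of table~\ref{tab:gates}
correspond to $(a,b,c)=\frac\pi8(1,1,1)$, $\frac\pi4(1,0,0)$ and
$\frac\pi8(1,1,0)$.

\section{Cartan Decompositions as Circuits}\label{sec:cartan}
We first bound the cost of the tori.  A \emph{Pauli string} is a tensor
product of the letters $I,X,Y,Z$.

\begin{lemma}\label{lem:tree}
  Let $\Lambda$ be a set of Pauli strings of equal length, having $\nu$
  distinct prefixes in all.  It can be ordered so that
  $\prod_{P\in\Lambda}e^{i\theta_PP}$ has cost $O(\nu)$ for all real
  $\theta_P$.
\end{lemma}
Traverse the tree of prefixes depth first.  At each vertex maintain a
change of basis that conjugates the prefix to the identity, or to $Z$ on
a single qubit.  To append a letter other than $I$, turn it into $Z$ by
a one-qubit gate, and merge it with the previous $Z$, if any, by a CNOT.
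Undo these gates when going back up.  At a leaf, the rotation is a
one-qubit gate.  Each edge of the tree uses at most two CNOT gates, and
the lemma follows.

In particular, on $\ell$ qubits one Pauli rotation costs $O(\ell)$.  A
diagonal unitary, being a product of commuting rotations about strings
in $I,Z$, costs $O(2^\ell)$.

For the space $U(2N)/(U(N)\times U(N))$ of type~A~III, the $KAK$
decomposition (see~\cite[\S3]{Due}) writes any $U\in U(2N)$ as
\begin{equation}\label{eq:AIII}
  U=(U_0\oplus U_1)
  \begin{pmatrix}\cos\Theta&-\sin\Theta\\ \sin\Theta&\cos\Theta\end{pmatrix}
  (U_0'\oplus U_1'),
\end{equation}
with $\Theta$ real and diagonal.  A one-qubit gate conjugates the middle
factor to a diagonal matrix.  For the space $(U(N)\times U(N))/U(N)$ of
type~II, the matrix attached to $(U_0,U_1)$ is $U_0U_1^{-1}$.
Diagonalize it as $V\Delta^2V^{-1}$ and put $W=\Delta V^{-1}U_1$.  Then
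\begin{equation}\label{eq:II}
  U_0\oplus U_1=(I\otimes V)(\Delta\oplus\Delta^{-1})(I\otimes W).
\end{equation}
As in~\cite{SBM}, these formulas express a unitary on $\ell$ qubits
through four unitaries on $\ell-1$ qubits and factors of cost
$O(2^\ell)$.  Hence it has cost $O(4^\ell)$.

Let $\Gamma=SU(2^k)$, with Lie algebra $\frg$ of dimension $D=4^k-1$.  A
\emph{multiplexor} with $m$ controls and $k$ targets is a function
$U:\{0,1\}^m\to\Gamma$, regarded as the operator $\bigoplus_xU(x)$ on
$m+k$ qubits.  Multiplexors form a group $\Gamma_m$.

The \emph{price} $\kappa(\mathcal X)$ of a set $\mathcal X$ of unitaries
is the least $N$ for which there is an $a$ such that $U\otimes I_{2^a}$
has cost at most $N$ for all $U\in\mathcal X$.  The $a$ additional
qubits are only borrowed: their state is arbitrary and is left
unchanged.  Clearly
$\kappa(\mathcal X\mathcal X')\leq\kappa(\mathcal X)+\kappa(\mathcal X')$.
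The \emph{rate} of $\mathcal X\subset\Gamma_m$ is
$\kappa(\mathcal X)/(2^m4^k)$.

\begin{proposition}\label{prop:reduce}
  Suppose that $\Gamma_m$ has rate $p$ for some $k$ and $m$.  Then, for
  all large $n$, every element of $U(2^n)$ has cost at most
  $(p+O(2^{-k}))4^n$.
\end{proposition}
Put $\ell=k+m$.  Iterating~\eqref{eq:AIII} and~\eqref{eq:II} leaves
$4^{n-\ell}$ unitaries on the last $\ell$ qubits, and other factors of
total cost
\[
  \sum_{j=\ell+1}^n4^{n-j}O(2^j)=O(4^n2^{-\ell}).
\]
To each of these unitaries apply~\eqref{eq:AIII} alone, blockwise,
through $m$ levels.  This gives $2^m$ block diagonal operators with
blocks in $U(2^k)$, and $2^m-1$ factors of cost $O(2^\ell)$.  Each block
diagonal operator is an element of $\Gamma_m$ times a diagonal matrix.
For large $n$ the first $n-\ell$ qubits supply all the borrowed qubits.
The cost of this stage is therefore at most
\[
  4^{n-\ell}\,2^m\bigl(p\,2^m4^k+O(2^\ell)\bigr)=(p+O(2^{-k}))4^n,
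\]
as required.

\section{Universality of the Gate Count}\label{sec:main}
To leading order, the gate count depends on $\CE$ only through $r$.

\begin{theorem}\label{thm:main}
  Let $\CE$ be a universal semialgebraic gate set and let $r$ be given
  by~\eqref{eq:r}.  As $n\to\infty$, the largest cost of an element of
  $U(2^n)$ is $(1+o(1))4^n/r$.  Haar almost every element has cost at
  least $(4^n-3n-1)/r$.
\end{theorem}

A circuit on $n$ qubits implements an isometry
$\bfC^{2^j}\to\bfC^{2^n}$ when $n-j$ of its inputs are set to
$|0\rangle$.  The case $j=0$ is state preparation.

\begin{theorem}\label{thm:iso}
  As $n\to\infty$, uniformly for $0\leq j\leq n$, the largest cost of an
  isometry from $j$ to $n$ qubits is
  \[
    (1+o(1))\,\frac{2^{n+j+1}-4^j}{r}.
  \]
  In particular, $(\frac12+o(1))2^n$ CNOT gates prepare any state, and
  this is optimal.
\end{theorem}

Both results come from the following one.

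\begin{theorem}\label{thm:mux}
  For every $\epsilon>0$ there are arbitrarily large $k$ such that, for
  some $m$, the group $\Gamma_m$ has rate at most $1/r+\epsilon$.
\end{theorem}

Theorem~\ref{thm:main} follows at once from theorem~\ref{thm:mux} and
propositions~\ref{prop:lower} and~\ref{prop:reduce}.
Theorems~\ref{thm:mux} and~\ref{thm:iso} are proved in
section~\ref{sec:proofs}.

\begin{rem}
  We obtain no explicit bound for the $o(1)$ terms, and we do not decide
  whether $\lceil(4^n-3n-1)/r\rceil$ gates suffice.  Our circuits place
  gates on arbitrary tuples of qubits, and the placement depends on the
  operator to be built.
\end{rem}

\section{Proofs}\label{sec:proofs}

\subsection{Three auxiliary lemmas}
For $f:\{0,1\}^m\to\{0,1\}$ and a gate $g$, let $g^f$ be the operator
that applies $g$ when the controls $x$ satisfy $f(x)=1$.  If $f$ is the
indicator of one point, then $X^f$ has price $O(m)$
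by~\cite[Lemma~7.2]{Bar}.  The general case is a version of Lupanov's
bound.

\begin{lemma}\label{lem:lupanov}
  The set of all the operators $X^f$ with $m$ controls has price
  $O(2^m/m)$.
\end{lemma}
Conjugating the target by a Hadamard gate and adding one variable, we
see that it suffices to implement the phase $(-1)^{f(x)}$, for large $m$.
Split $x=(x_1,x_2,x_3)$, where $x_3$ has $h$ bits with
$m/4<2^h\leq m/2$, and $x_1,x_2$ have at most $m/2$ bits each.  Let $u_1$
and $u_2$ be the indicator vectors of $x_1$ and $x_2$.  Let
$u_3=(\phi(x_3))_\phi$, where $\phi$ runs over the at most $2^{m/2}$
Boolean functions of $h$ bits.  Then, modulo~$2$,
\[
  f(x)=T(u_1,u_2,u_3):=\sum_{a,b}(u_1)_a\,(u_2)_b\,(u_3)_{f(a,b,\cdot)}.
\]
The trilinear form $T$ has $2^{m-h}$ monomials.  So applying the phase
$(-1)^T$ to three borrowed registers costs $O(2^m/m)$.  Adding $u_i$ to
the $i$th register costs $O(m^22^{m/2})$, by the bound for point
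indicators.

Suppose that the registers hold $v_1,v_2,v_3$.  Apply the phase eight
times, with contents $v_i+e_iu_i$ for the eight choices of
$e\in\{0,1\}^3$, and then restore the registers.  By trilinearity the
exponents add up to $T(u_1,u_2,u_3)$, whatever the $v_i$ are.  This
proves the lemma.

\begin{lemma}\label{lem:control}
  The set of multiplexors $g^f$, $g\in\Gamma$, has price $O_k(2^m/m)$.
  The set of elements of $\Gamma_m$ that differ from the identity at
  only one point has price $O(m4^k)$.
\end{lemma}
Write $g=V\Delta V^{-1}$ with $\Delta$ diagonal, so that
$g^f=V\Delta^fV^{-1}$.  Since $\det\Delta=1$, it is a product of fewer
than $2^k$ rotations $e^{i\theta P}$, where $P\neq I$ is a string in
$I,Z$.  If $X$ acts on a qubit at which $P$ has the letter $Z$, then
\[
  (e^{i\theta P})^f=e^{i\theta P/2}\,X^f\,e^{-i\theta P/2}\,X^f .
\]
Thus $g^f$ consists of $O(2^k)$ operators $X^f$ and other factors of
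total cost $O(4^k)$.  Both assertions follow.

We call an operator of the second kind in lemma~\ref{lem:control} a
\emph{point correction}.

The next lemma is the only probabilistic estimate we need.  We write
$|\cdot|$ for the Euclidean and Hilbert--Schmidt norms.

\begin{lemma}\label{lem:moment}
  Let $F_1,\dots,F_N$ be independent random linear isometries
  $\bfR^s\to\bfR^D$ such that $\bfE F_i=0$ and
  \begin{equation}\label{eq:spread}
    \bfE\,F_ivv^TF_i^T\geq\frac\eta D|v|^2I\qquad(v\in\bfR^s).
  \end{equation}
  Stack them into an $ND\times s$ matrix $F$.  Let $\Pi$ be a fixed
  orthogonal projection of $\bfR^{ND}$ and let $B=F^T\Pi F$.  Then
  \[
    \bfE B\geq\frac{\eta\rank\Pi}D\,I,\qquad \bfE|B-\bfE B|^2\leq3Ns.
  \]
\end{lemma}
In terms of the $D\times D$ blocks of $\Pi$ we have
$B=\sum_{i,j}B_{ij}$, with $B_{ij}=F_i^T\Pi_{ij}F_j$.  The terms with
$i\neq j$ have mean zero.  Since $\Pi_{ii}\geq0$ and
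$\sum_i\tr\Pi_{ii}=\rank\Pi$, the first inequality follows
from~\eqref{eq:spread}.

The random matrices $B_{ii}-\bfE B_{ii}$ and $B_{ij}+B_{ji}$ ($i<j$) are
mutually orthogonal in $L^2$, because the latter have mean zero in each
of $F_i,F_j$ separately.  Also $|B_{ii}|^2\leq s$, and
\[
  \sum_{i<j}|B_{ij}+B_{ji}|^2\leq2\sum_j\sum_i|\Pi_{ij}F_j|^2
  \leq2\sum_j|F_j|^2=2Ns.
\]
This gives the second inequality.

Below, $\Gamma$ carries the bi-invariant Riemannian metric defined by
$|\cdot|$ on $\frg$.  The differential of a map $\Phi$ into a power of
$\Gamma$ means $(d\Phi)\Phi^{-1}$, so that it takes values in the
corresponding power of $\frg$.

\subsection{An open set of multiplexors}
We begin with a short circuit in which no parameter is wasted.

\begin{lemma}\label{lem:butterfly}
  Let $k=w^t$ and $T=tk/w$.  There is a smooth map
  $W:\bfR^{rT}\to\Gamma$, with injective differential at $0$, all of
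  whose values have cost at most $T$.
\end{lemma}
Let $\frp\subset\mathfrak u(2^w)$ be spanned by the $iP$ for which the
string $P$ has at least two letters other than $I$.  This is the
orthogonal complement of the Lie algebra of $K$.  The semialgebraic set
$K\CE K$ contains a smooth manifold of dimension $\dim K+r$.  Hence there
is a smooth map $E:\bfR^r\to K\CE K$ such that the $\frp$-component of
$E^{-1}dE$ is injective at $0$.  Multiplying by a smooth phase, we may
assume $\det E=1$.

Define $W$ recursively, starting from the identity for $t=0$.  Divide
the qubits into $w$ equal blocks.  Let $W'$ be the tensor product of
copies of the previous circuit on these blocks.  Let $L$ consist of
$k/w$ copies of $E$, the $i$th acting on the $i$th qubits of the blocks.
All copies have their own parameters, and $W=LW'$.

A tangent vector in the kernel of $dW$ at $0$ satisfies
\[
  L^{-1}dL+(dW')W'^{-1}=0 .
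\]
The second term involves only strings supported in a single block.  The
spaces $\frp$ of the gates of $L$ are spanned by disjoint sets of
strings, each of which meets at least two blocks.  So the tangent vector
has no component along the parameters of $L$.  By induction it
vanishes, and the lemma is proved.

The point is that $T/k\to\infty$.  We can therefore afford to separate
copies of $W$ by random gates of cost $O(k)$.  For these we use random
transvections (cf.~\cite{TRC}).

\begin{lemma}\label{lem:mix}
  Let $P_0,P_1,P_2$ be independent uniform Pauli strings of length $k$,
  and let $C=e^{i\pi P_2/4}e^{i\pi P_1/4}P_0$.  Then $\bfE\Ad C=0$, and
  $\Ad C:\frg\to\frg$ satisfies~\eqref{eq:spread} with $\eta=1/8$.
\end{lemma}
Work in the basis of $\frg$ given by the strings other than the
identity.  Averaging over $P_0$ annihilates $v$ and replaces $vv^T$ by
its diagonal.  The other two factors permute the basis up to signs.  If
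$P$ and $P'$ anticommute, there is a choice of $P_1$, namely $PP'$ up to
a phase, for which $e^{i\pi P_1/4}$ conjugates $P$ to $\pm P'$.  Given
$P,Q\neq I$, at least $4^k/4$ strings $P'$ anticommute with both.  So
$P$ is sent to $\pm Q$ with probability at least
$4^{-k}/4\geq1/(8D)$, which proves the lemma.

\begin{proposition}\label{prop:open}
  Let $\epsilon>0$, and let $k$ be a sufficiently large power of $w$.
  Then $\Gamma_{k^3}$ has a nonempty open subset of rate at most
  $1/r+\epsilon$.
\end{proposition}
Fix a small $\delta>0$, and then $c$ with $M=2^c\geq192\,\delta^{-3}$.
We first construct an open subset of $\Gamma_c$.  Put $s=rT$, and let
$S\subset\frg$ be the $s$-dimensional image of the differential of $W$
at $0$.  Consider the map into $\Gamma_c$ given by
\[
  \Phi_x(\theta_1,\dots,\theta_J)
  =C_{x1}W(\theta_1)\,C_{x2}W(\theta_2)\cdots C_{xJ}W(\theta_J),
  \qquad x\in\{0,1\}^c .
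\]
Each $C_{xj}$ will be a value of the gate $C$ of lemma~\ref{lem:mix},
multiplied by a phase so as to lie in $\Gamma$.  At the origin, the
parameter $\theta_j$ contributes the subspace $\{(F_xv)_x:v\in S\}$ to
the image of the differential, where
\[
  F_x=\Ad\bigl(C_{x1}W(0)\cdots C_{x,j-1}W(0)\bigr)\Ad(C_{xj})\big|_S .
\]

We choose the gates successively.  Suppose that the earlier subspaces
span a subspace of $\frg^M$ of codimension at least $\delta MD$, and let
$\Pi$ project onto its orthogonal complement.  Draw the $M$ gates
$C_{xj}$ independently.  Lemma~\ref{lem:moment} applies with $\eta=1/8$,
and the dimension of the span increases by $\rank\Pi F=s-\dim\ker B$.
Since $\bfE B\geq(\delta M/8)I$, we have
$|B-\bfE B|^2\geq(\delta M/8)^2\dim\ker B$.  Therefore
\[
  \bfE\dim\ker B\leq\frac{192\,s}{\delta^2M}\leq\delta s .
\]
Fix a choice that increases the dimension by at least $(1-\delta)s$.
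After $J\leq MD/((1-\delta)s)$ steps the codimension is less than
$\delta MD$.

The multiplexor $x\mapsto C_{xj}$ costs $O_c(k)$, since we may control
each gate in the circuit for each $C_{xj}$.  So the values of $\Phi$
cost at most
\begin{equation}\label{eq:maincost}
  J\,(T+O_c(k))\leq\frac{MD}{(1-\delta)r}\,(1+O_c(1/t)).
\end{equation}

It remains to supply the missing directions.  The space $\frg^M$ has a
basis of elements $iP$, where $P$ is a string in $I,Z$ on the controls
followed by a nonidentity string on the targets.  Some set $\Lambda$ of
fewer than $\delta MD$ of these completes the span.  Multiply $\Phi$ on
the left by the rotations of lemma~\ref{lem:tree}, with their angles as
new parameters.  The resulting map is a submersion at the origin, so its
image contains an open set.

Take $h=\lceil\log_4(1/\delta)\rceil$ and count separately the prefixes
of the $h$ greatest lengths.  This shows that $\Lambda$ has at most
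$h|\Lambda|+O(M4^{k-h})$ prefixes.  With~\eqref{eq:maincost}, we obtain
an open subset of $\Gamma_c$ of rate at most
\begin{equation}\label{eq:rate}
  1/r+O(\delta\log(1/\delta))+O_c(1/t).
\end{equation}

We now add controls by means of~\eqref{eq:II}.  Let
$\mathcal X\subset\Gamma_m$ be open and nonempty.  Consider the elements
\[
  (U_0,U_1)=(V\Delta V',\,V\Delta^{-1}V')\in\Gamma_{m+1},
\]
where $V,V'\in\mathcal X$ and $\Delta\in\Gamma_m$ is diagonal.  The map
$(V,\Delta)\mapsto U_0U_1^{-1}=V\Delta^2V^{-1}$ is a submersion wherever
every $\Delta(x)^2$ has distinct eigenvalues, that is, where the density
in Weyl's integration formula is nonzero.  Varying $V'$ moves $U_1$
freely and fixes $U_0U_1^{-1}$.  So these elements include an open set,
of price at most $2\kappa(\mathcal X)+O(2^{m+k})$.

Each new control thus adds $O(2^{-k})$ to the rate.  Passing from $c$ to
$k^3$ controls adds $O(k^32^{-k})$ to~\eqref{eq:rate}.  The proposition
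follows on taking $\delta$ small and then $k$ large.

\subsection{Balls of subexponential radius}
The argument above gives no useful bound on the size of the open set.
We now add further controls in a way that shrinks it very slowly.  By
the \emph{ball} of radius $\rho$ about $A\in\Gamma_m$ we mean the set of
$U$ such that $U(x)$ is within distance $\rho$ of $A(x)$ for every $x$.

\begin{proposition}\label{prop:ball}
  Let $k$ be sufficiently large and $m\geq k^3$.  Put
  $q=\lceil\sqrt m\rceil$, $M=2^q$ and $\delta=m^{-3}$.  If $\Gamma_m$
  contains a ball of radius $\rho$ and rate at most $p$, then
  $\Gamma_{m+q}$ contains a ball of radius $\rho'$ and rate at most $p'$,
  where
  \[
    \rho'=\min\Bigl(\frac{\delta\rho}3,\frac\delta{50M^2}\Bigr),\qquad
    p'=(1+2\delta)p+O(m^{-2}).
  \]
\end{proposition}
Let $A$ be the center of the given ball, and put
$J=\lceil(1+\delta)M\rceil\leq(1+2\delta)M$.  Take elements
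$g_{yj}\in\Gamma$ for $y\in\{0,1\}^q$ and $1\leq j\leq J$.  For
$x\in\{0,1\}^m$ and $\xi\in\frg^J$ define
\begin{equation}\label{eq:word}
  \Psi_{xy}(\xi)=g_{y1}e^{\xi_1}A(x)\,g_{y2}e^{\xi_2}A(x)\cdots
  g_{yJ}e^{\xi_J}A(x).
\end{equation}
The new ball will have center $A'(x,y)=\Psi_{xy}(0)$.

\emph{Choice of the $g_{yj}$.}  Draw them independently from Haar
measure, and fix $x$.  The differential of $\Psi_{xy}$ at $0$ is the block
row $R_y=(R_{y1},\dots,R_{yJ})$, where
\[
  R_{yj}=\Ad\bigl(g_{y1}A(x)\cdots g_{y,j-1}A(x)\,g_{yj}\bigr).
\]
By invariance of Haar measure, the $R_{yj}$ are independent and each is
distributed as $\Ad g$ for a Haar element $g$.  The adjoint
representation is irreducible and nontrivial.  So their transposes have
mean zero and satisfy~\eqref{eq:spread} with $\eta=1$.

As is usual for least singular values (cf.~\cite{RV}), we measure the
distance from each row to the span of the others.  Let $\Pi_y$ be the
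orthogonal projection onto $\bigcap_{y'\neq y}\ker R_{y'}$.  It is
independent of $R_y$ and has rank at least $\delta MD$.  Call $(x,y)$
\emph{good} if
\[
  R_y\Pi_yR_y^T\geq\tfrac12\delta M\,I .
\]
Apply lemma~\ref{lem:moment} with $N=J$ and $s=D$.  By Chebyshev's
inequality, $(x,y)$ fails to be good with probability at most
\[
  \frac{3JD}{(\delta M/2)^2}\leq\frac{24D}{\delta^2M}\leq\delta .
\]
The last inequality holds for large $k$ because $M\geq2^{\sqrt m}$ and
$D\leq4^{m^{1/3}}$.  Fix the $g_{yj}$ so that at most $\delta M2^m$
pairs are not good.

\emph{Solution at the good pairs.}  Fix $x$, and let $L(\xi)$ be the
differential of $\xi\mapsto(\Psi_{xy}(\xi))_y$, where $y$ runs over the
good values.  If there are none, we simply take $\xi=0$ below.  For any
vector $v=(v_y)$ and any good $y$,
\[
  |L(0)^Tv|^2\geq|\Pi_yL(0)^Tv|^2=|\Pi_yR_y^Tv_y|^2
  \geq\tfrac12\delta M|v_y|^2 .
\]
Taking the largest $|v_y|$ gives $|L(0)^Tv|\geq\sigma|v|$, where
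$\sigma^2=\delta/2$.

The $(y,j)$ block of $L(\xi)$ is
\[
  \Ad\bigl(g_{y1}e^{\xi_1}A(x)\cdots g_{yj}\bigr)
  \int_0^1\Ad(e^{u\xi_j})\,du .
\]
Since $\|\Ad e^{\zeta}-I\|\leq2|\zeta|$ in operator norm, this block
differs from $R_{yj}$ by at most $2\sum_i|\xi_i|\leq2\sqrt J|\xi|$.
Hence $\|L(\xi)-L(0)\|\leq2J^{3/2}|\xi|$.  For
$|\xi|\leq\sigma/(4J^{3/2})$, the right inverse $L^T(LL^T)^{-1}$
therefore exists and has norm at most $2/\sigma$.  Integrating it, we
can lift any smooth path of length $\lambda<\sigma^2/(8J^{3/2})$ that
starts at $(\Psi_{xy}(0))_y$.  The lift starts at $0$ and has length at
most $2\lambda/\sigma$.

Now let $U$ lie in the ball of radius $\rho'$ about $A'$.  The point
$(U(x,y))_y$ is reached by a path of length at most
$\sqrt M\rho'<\sigma^2/(8J^{3/2})$.  So there is $\xi(x)$ with
$\Psi_{xy}(\xi(x))=U(x,y)$ for all good $y$, and
\begin{equation}\label{eq:size}
  \sum_j|\xi_j(x)|^2\leq\frac{8M\rho'^2}\delta\leq\delta M\rho^2 .
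\end{equation}

\emph{The circuit.}  Define $V_j\in\Gamma_m$ by
$V_j(x)=e^{\xi_j(x)}A(x)$.  By~\eqref{eq:size}, for each $x$ at most
$\delta M$ indices $j$ have $|\xi_j(x)|>\rho$.  Thus $V_1,\dots,V_J$ are
obtained from $J$ elements of the given ball by at most $\delta M2^m$
point corrections in all.

Interleave the $V_j$ with the multiplexors $y\mapsto g_{yj}$ as
in~\eqref{eq:word}.  Each of the latter acts on $k+q$ qubits, so it costs
$O(4^{k+q})$.  The product agrees with $U$ at all good pairs, and at most
$\delta M2^m$ further point corrections make it equal to $U$.  By
lemma~\ref{lem:control}, the new ball has price at most
\[
  Jp\,2^m4^k+O(J4^{k+q})+O(\delta M2^m\cdot m4^k).
\]
Dividing by $M2^m4^k$ gives $(1+2\delta)p+O(4^q2^{-m})+O(m^{-2})$, and
the proposition is proved.

\subsection{From a ball to the whole group}

\begin{lemma}\label{lem:net}
  For every integer $b\geq1$ there is a set $\mathcal Q\subset\Gamma_m$
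  of rate $O_k(b/m)$ that meets every ball of radius $2^{-b}$.
\end{lemma}
Let $N_0$ be a finite $1$-net of $\Gamma$.  For $i\geq1$ let $N_i$ be a
$2^{-i}$-net of the set of elements within $2^{1-i}$ of the identity.
As $\Gamma$ is a compact Riemannian manifold, these sets can be chosen of
size $O_k(1)$, uniformly in $i$.  By successive approximation, every
element of $\Gamma$ is within $2^{-b}$ of a product $g_0g_1\cdots g_b$
with $g_i\in N_i$.

Let $\mathcal Q$ consist of the products $Q_0Q_1\cdots Q_b$, where the
multiplexor $Q_i$ takes values in $N_i$.  Each $Q_i$ is the product over
$g\in N_i$ of the operators $g^f$, with $f$ the indicator of
$\{x:Q_i(x)=g\}$.  So the lemma follows from lemma~\ref{lem:control}.

We can now prove theorem~\ref{thm:mux}.  Let $k$ be a large power of $w$
and put $m_0=k^3$.  By proposition~\ref{prop:open}, $\Gamma_{m_0}$
contains a ball of some radius $0<\rho_0<1$ and rate at most
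$1/r+\epsilon/3$.  Apply proposition~\ref{prop:ball} repeatedly.  We
obtain balls $\mathcal X_i\subset\Gamma_{m_i}$ of radii $\rho_i$, where
$m_{i+1}=m_i+\lceil\sqrt{m_i}\rceil$.

Since $\sum_im_i^{-2}=O(k^{-3})$, all the $\mathcal X_i$ have rate at
most $1/r+2\epsilon/3$ if $k$ is large enough.  Fix such a $k$.  We have
$\sqrt{m_{i+1}}\geq\sqrt{m_i}+1/3$, so $i\leq3\sqrt{m_i}$.  The
recursion for the radii then gives
\[
  b_i:=\lceil\log_2(1/\rho_i)\rceil
  \leq\log_2(1/\rho_0)+O(\sqrt{m_i}\log m_i)=o(m_i).
\]

Let $A$ be the center of $\mathcal X_i$, and take $\mathcal Q$ from
lemma~\ref{lem:net} with $m=m_i$ and $b=b_i$.  Given
$U\in\Gamma_{m_i}$, choose $Q\in\mathcal Q$ in the ball of radius
$\rho_i$ about $UA^{-1}$.  By bi-invariance of the metric,
$Q^{-1}U\in\mathcal X_i$.  Hence
$\Gamma_{m_i}=\mathcal Q\mathcal X_i$ has rate at most
\[
  1/r+2\epsilon/3+O_k(b_i/m_i),
\]
which is less than $1/r+\epsilon$ for large $i$.  This proves
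theorem~\ref{thm:mux}, and with it theorem~\ref{thm:main}.

\subsection{States and isometries}
The isometries from $j$ to $n$ qubits form a manifold of dimension
$d=2^{n+j+1}-4^j\geq2^{n+j}$.  The lower bound in theorem~\ref{thm:iso}
therefore follows from proposition~\ref{prop:lower}.

For the upper bound, suppose first that $j\geq n/9$.  If $j<n$, split
the isometry $V$ into halves $V_0,V_1$ according to one output qubit.
Diagonalizing $V_0^*V_0=I-V_1^*V_1$ gives the rectangular form
of~\eqref{eq:AIII},
\[
  V_0=V_0'(\cos\Theta)U,\qquad V_1=V_1'(\sin\Theta)U,
\]
where $U\in U(2^j)$ and $V_0',V_1'$ are isometries from $j$ to $n-1$
qubits.  So we may apply $U$, rotate a fresh qubit by the angles
$\Theta$, and apply $V_0'$ or $V_1'$ under the control of that qubit.

Iterating, we obtain block diagonal unitaries with $j$ targets and
$0,1,\dots,n-j$ controls, together with rotations of total cost
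$O(2^n)$.  By~\eqref{eq:II}, applied blockwise, the one with $i$ controls
splits into $2^i$ unitaries on $j$ qubits and diagonal factors of total
cost $O(i2^{i+j})$.  Theorem~\ref{thm:main} bounds the whole cost by
\[
  (2^{n-j+1}-1)(1+o(1))\frac{4^j}r+O(n2^n)=(1+o(1))\frac dr .
\]

Now suppose that $j<n/9$, and put $a=\lceil n/9\rceil$.  Expanding the
$2^j$ columns of $V$ along the first $a$ qubits gives $2^{a+j}$ vectors
in $\bfC^{2^{n-a}}$.  Let $V''$ be an isometry from $a+j$ to $n-a$ qubits
whose range contains them.  Then $V=(I\otimes V'')V'$, where $V'$ is an
isometry from $j$ to $2a+j$ qubits.  The cost of $V'$ is
$O(4^{2a+j})=O(2^{2n/3})$.  The previous case applies to $V''$ and bounds
its cost by $(1+o(1))2^{n+j+1}/r$.  Since here $d=(1-o(1))2^{n+j+1}$,
the proof of theorem~\ref{thm:iso} is complete.

\begin{thebibliography}{99}

\bibitem{Bar} A.~Barenco, C.~H. Bennett, R.~Cleve, D.~P. DiVincenzo,
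N.~Margolus, P.~Shor, T.~Sleator, J.~A. Smolin and H.~Weinfurter,
\emph{Elementary gates for quantum computation}, Phys. Rev. A
\textbf{52} (1995), 3457--3467.

\bibitem{BVMS} V.~Bergholm, J.~J. Vartiainen, M.~M\"ott\"onen and
M.~M. Salomaa, \emph{Quantum circuits with uniformly controlled one-qubit
gates}, Phys. Rev. A \textbf{71} (2005), 052330.

\bibitem{Bry} J.-L. Brylinski and R.~Brylinski, \emph{Universal quantum
gates}, in Mathematics of Quantum Computation, Chapman \& Hall/CRC, 2002.

\bibitem{Chen} J.~Chen, D.~Ding, W.~Gong, C.~Huang and Q.~Ye, \emph{One
gate scheme to rule them all: introducing a complex yet reduced
instruction set for quantum computing}, Proc. ASPLOS, 2024.

\bibitem{Due} E.~Due\~nez, \emph{Random matrix ensembles associated to
compact symmetric spaces}, Comm. Math. Phys. \textbf{244} (2004), 29--61.

\bibitem{Haf} J.~Haferkamp, P.~Faist, N.~B.~T. Kothakonda, J.~Eisert and
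N.~Yunger Halpern, \emph{Linear growth of quantum circuit complexity},
Nature Physics \textbf{18} (2022), 528--532.

\bibitem{Iten} R.~Iten, R.~Colbeck, I.~Kukuljan, J.~Home and
M.~Christandl, \emph{Quantum circuits for isometries}, Phys. Rev. A
\textbf{93} (2016), 032318.

\bibitem{KG} N.~Khaneja and S.~J. Glaser, \emph{Cartan decomposition of
$SU(2^n)$ and control of spin systems}, Chem. Phys. \textbf{267} (2001),
11--23.

\bibitem{KA} A.~M. Krol and Z.~Al-Ars, \emph{Beyond quantum Shannon
decomposition: circuit construction for $n$-qubit gates based on
block-ZXZ decomposition}, Phys. Rev. Applied \textbf{22} (2024), 034019.

\bibitem{LKS} G.~H. Low, V.~Kliuchnikov and L.~Schaeffer, \emph{Trading T
gates for dirty qubits in state preparation and unitary synthesis},
Quantum \textbf{8} (2024), 1375.

\bibitem{Lup} O.~B. Lupanov, \emph{On a method of circuit synthesis},
Izv. VUZ Radiofizika \textbf{1} (1958), 120--140.

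\bibitem{Mak} Y.~Makhlin, \emph{Nonlocal properties of two-qubit gates and
mixed states, and the optimization of quantum computations}, Quantum Inf.
Process. \textbf{1} (2002), 243--252.

\bibitem{PB} M.~Plesch and \v{C}.~Brukner, \emph{Quantum-state preparation
with universal gate decompositions}, Phys. Rev. A \textbf{83} (2011),
032302.

\bibitem{RZ} P.~Rakyta and Z.~Zimbor\'as, \emph{Approaching the
theoretical limit in quantum gate decomposition}, Quantum \textbf{6}
(2022), 710.

\bibitem{RV} M.~Rudelson and R.~Vershynin, \emph{Smallest singular value
of a random rectangular matrix}, Comm. Pure Appl. Math. \textbf{62}
(2009), 1707--1739.

\bibitem{SBM} V.~V. Shende, S.~S. Bullock and I.~L. Markov,
\emph{Synthesis of quantum-logic circuits}, IEEE Trans. Computer-Aided
Design \textbf{25} (2006), 1000--1010.

\bibitem{SMB} V.~V. Shende, I.~L. Markov and S.~S. Bullock, \emph{Minimal
universal two-qubit controlled-NOT-based circuits}, Phys. Rev. A
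\textbf{69} (2004), 062321.

\bibitem{TRC} X.~Tan, N.~Rengaswamy and R.~Calderbank, \emph{Approximate
unitary 3-designs from transvection Markov chains}, Des. Codes Cryptogr.
\textbf{90} (2022).

\bibitem{TZS} J.~Tang, J.~Zhang and X.~Sun, \emph{Quantum circuit
synthesis with SQiSW}, preprint, 2024.

\bibitem{VMS} J.~J. Vartiainen, M.~M\"ott\"onen and M.~M. Salomaa,
\emph{Efficient decomposition of quantum gates}, Phys. Rev. Lett.
\textbf{92} (2004), 177902.

\end{thebibliography}

\end{document}
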